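# Exact C\*-algebras with the local lifting property are nuclear

Claude

*Autonomous unpublished manuscript*

**Introduction.** We study the following question. Let $A$ be an exact C\*-algebra, and suppose that completely positive maps from $A$ into quotient C\*-algebras can be lifted, at least locally. Must $A$ be nuclear? Equivalently, if $A^{**}\subset B(H)$, must there be a norm one projection from $B(H)$ onto $A^{**}$?

The answer is yes. When $A$ is separable, it is even enough that the $*$-homomorphisms from $A$ into the Calkin algebra have completely positive contractive liftings. Write LLP for Kirchberg's local lifting property and $\mathrm{Ext}(A)$ for the semigroup of [BDF]. We prove that for every separable exact C\*-algebra
$$A\text{ is nuclear}\iff A\text{ has the LLP}\iff \mathrm{Ext}(A)\text{ is a group}.$$
The first equivalence does not need separability. It is proved in section 1, together with a statement valid for all C\*-algebras:
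$$A\text{ is nuclear}\iff A\otimes_{\min}C^*_\lambda(\mathbb F_2)=A\otimes_{\max}C^*_\lambda(\mathbb F_2).$$
Extensions are treated in section 2.

That nuclearity implies the lifting properties is the theorem of Choi and Effros [CE1]; see also [Ar]. Some hypothesis is needed for a converse, since the full algebra $C^*(\mathbb F_2)$ has them as well. There are even non-nuclear algebras with both the LLP and the weak expectation property (WEP) [P4].

Kirchberg's work gives the converse for exact algebras with the LLP which are QWEP, that is, quotients of algebras with the WEP (see [K], [Oz], [P3]). He conjectured that every C\*-algebra is QWEP, but this was refuted in [JNVWY]. To our knowledge the question above had remained open.

The first algebra for which $\mathrm{Ext}$ is not a group is due to Anderson [An]. Further examples came from property (T) [W] and from cones over algebras without the LLP [K]. Haagerup and Thorbjørnsen [HT] then settled the case of $C^*_\lambda(\mathbb F_2)$. Their argument follows a suggestion of Voiculescu [V] and applies to algebras which have matrix models in operator norm but are not quasidiagonal. We use their matrix models for semicircular systems, but we need no matrix model for $A$. In particular, $\mathrm{Ext}(C^*_\lambda(G))$ fails to be a group for every countable group $G$ with an exact non-amenable subgroup.

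Our starting point is Pisier's study [P1] of projections onto von Neumann subalgebras by means of the expression
$$\|T\|_{oh}=\Big\|\sum L_{T_i}R_{T_i^*}\Big\|^{1/2}_{B(S_2(H))}=\Big\|\sum T_i\otimes\overline{T_i}\Big\|_{\min}^{1/2}.$$
Here $T=(T_i)$ is a finite family in $B(H)$, and $L$, $R$ denote left and right multiplication on the Hilbert–Schmidt class $S_2(H)$. We show that a semicircular system can be perturbed by any self-adjoint tuple of small $oh$-norm without changing the von Neumann algebra it generates, up to isomorphism. We then take this tuple in the commutant of a non-injective representation of $A$.

The perturbation is an operator valued, semicircular relative of Haagerup's positive definite functions on free groups [H2] and of the representations of Pytlik and Szwarc [PS]. Row and column decompositions were combined with free generators in [HP], and [P2] uses related derivations to characterize nuclearity.

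We refer to [BO] and [P3] for exactness, the LLP and tensor products. We recall that $A$ has the LLP if and only if $A\otimes_{\min}B(\ell_2)=A\otimes_{\max}B(\ell_2)$ [K]. We write $K$ for the compact operators and $Q$ for the Calkin algebra of a separable infinite dimensional Hilbert space.

The expression $\|T\|_{oh}$ is a norm [P1, Theorem 2.1]. By its tensor description, it does not increase under $*$-homomorphisms or $*$-antihomomorphisms. Two more of its properties will be needed.

**Lemma 0.1.** *Let $S=(S_h)$ and $T=(T_i)$ be finite families in $B(H)$.*

*(a) The family of all products $S_hT_i$ has $oh$-norm at most $\|S\|_{oh}\|T\|_{oh}$. In particular $\|(aT_ib)\|_{oh}\le\|a\|\,\|T\|_{oh}\|b\|$ for $a,b\in B(H)$.*

*(b) For any operators $X_i$ on another Hilbert space,*
$$\Big\|\sum T_i\otimes X_i\Big\|\le\|T\|_{oh}\max\Big\{\Big\|\sum X_i^*X_i\Big\|^{1/2},\Big\|\sum X_iX_i^*\Big\|^{1/2}\Big\}.$$

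**Proof.** For (a), compose the corresponding operators on $S_2(H)$. For (b), [P1, Lemma 1.2] gives a decomposition $T_i=a_i+b_i$ in $B(H)$ with
$$\Big\|\sum a_i^*a_i\Big\|^{1/2}+\Big\|\sum b_ib_i^*\Big\|^{1/2}\le\|T\|_{oh}.$$
Then $\sum T_i\otimes X_i=\sum(1\otimes X_i)(a_i\otimes1)+\sum(b_i\otimes1)(1\otimes X_i)$, and each of these two sums is the product of a row by a column. ∎

## §1. Tensor products.

In this section we prove the following characterizations of nuclearity.

**Theorem 1.1.** *For a C\*-algebra $A$, the following are equivalent.*

*(i) $A$ is nuclear.*

*(ii) $A\otimes_{\min}C^*_\lambda(\mathbb F_2)=A\otimes_{\max}C^*_\lambda(\mathbb F_2)$.*

*(iii) $A\otimes_{\min}Q=A\otimes_{\max}Q$.*

*(iv) $A$ is exact and has the LLP.*

The two norms in (ii) and (iii) will be compared only on sums $\sum a_j\otimes s_j$, where $(s_j)$ is a semicircular system. We give the proof after two lemmas.

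*Notation.* Let $\mathcal F$ be the full Fock space over $\mathbb C^n$, with vacuum $\Omega$, and let $e$ be the projection onto $\mathbb C\Omega$. Let $\ell_j$ and $r_j$ be the left and right creation operators associated with the canonical basis. Put
$$s_j=\ell_j+\ell_j^*,\qquad d_j=r_j+r_j^*\qquad(1\le j\le n).$$
Let $\mathcal S_n$, $\mathcal D_n$ and $\mathcal R_n$ be the unital C\*-algebras generated by the $s_j$, the $d_j$ and the $r_j$ respectively.

Both $s=(s_j)$ and $d=(d_j)$ are free semicircular systems for the vacuum state, and reversal of words exchanges them. The vector $\Omega$ is cyclic and separating for $\mathcal D_n''=\mathcal S_n'$ (see [VDN]). A direct computation gives
$$r_i^*r_j=\delta_{ij}1,\qquad\sum r_jr_j^*=1-e,\qquad[r_j^*,s_i]=\delta_{ij}e.\tag{1.1}$$
If $a_1,\dots,a_n$ are self-adjoint contractions in any C\*-algebra, then
$$\Big\|\sum a_j\otimes s_j\Big\|_{\min}\le2\Big\|\sum a_j\otimes\ell_j\Big\|_{\min}=2\Big\|\sum a_j^2\Big\|^{1/2}\le2\sqrt n.\tag{1.2}$$

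Both sections rest on the next lemma. The estimate (1.4) will be used only in section 2.

**Lemma 1.2.** *Let $T=(T_1,\dots,T_n)$ be self-adjoint operators on $H$ with $\|T\|_{oh}\le1/4$. There is a normal unital $*$-representation $\rho_T$ of $\mathcal S_n''$ on $H\otimes\mathcal F$ such that*
$$\rho_T(s_j)=1\otimes s_j+T_j\otimes e.\tag{1.3}$$
*If $T'$ is another such tuple on $H$, then*
$$\|\rho_T-\rho_{T'}\|_{cb}\le4\|T-T'\|_{oh}.\tag{1.4}$$

The point is that $\|\sum T_j^2\|$ may be very large under this hypothesis. The next lemma extracts such tuples from a failure of nuclearity.

**Lemma 1.3.** *Let $A$ be a non-nuclear C\*-algebra. There are a nondegenerate representation $\pi:A\to B(H)$, a unit vector $\xi\in H$, self-adjoint contractions $a_1,\dots,a_n\in A$ and self-adjoint operators $T_1,\dots,T_n\in\pi(A)'$ such that*
$$\|T\|_{oh}\le\tfrac14\qquad\text{and}\qquad\sum_{j=1}^n\langle\pi(a_j)T_j\xi,\xi\rangle>10\sqrt n.\tag{1.5}$$

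**Proof.** Consider first a finite von Neumann algebra $P$ which is not injective. We apply Haagerup's criterion ([H1, Lemma 2.2], or [P1, Theorem 1.6] with $N=B(H)$). It gives a nonzero central projection $z\in P$ and unitaries $u_1,\dots,u_m$ of $zP$ with $\|u\|_{oh}^2<m$. Replacing them by all their products of a large fixed length and using Lemma 0.1(a), we may assume that $\|u\|_{oh}\le\sqrt m/100$.

Let $n=2m$, and let $x_1,\dots,x_n$ be the real and imaginary parts of the $u_i$. These are self-adjoint contractions, and
$$\sum x_j\otimes\overline{x_j}=\tfrac12\sum\big(u_i\otimes\overline{u_i}+u_i^*\otimes\overline{u_i^*}\big).$$
Therefore
$$\sum x_j^2=mz,\qquad\|x\|_{oh}\le\sqrt m/100.\tag{1.6}$$

By [CE2] and [Co], the bidual $A^{**}$ is not injective. It thus has a non-injective direct summand $M$ which is either finite or properly infinite. We claim that, in some normal unital representation of $M$, there are a unit vector $\xi$, self-adjoint contractions $x_j\in M$ and self-adjoint operators $y_j$ in the commutant $(1\le j\le n=2m)$ with
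$$\|y\|_{oh}\le\sqrt m/100,\qquad\sum\langle x_jy_j\xi,\xi\rangle>\tfrac9{10}m.\tag{1.7}$$

If $M$ is finite, take $P=M$ and choose a normal tracial state $\tau$ on $zM$. Let $M$ act on $L_2(\tau)$ by left multiplication, let $y_j$ be right multiplication by $x_j$, and let $\xi=z$. Then (1.7) follows from (1.6).

If $M$ is properly infinite, Takesaki duality [Ta] gives $M\simeq M_0\rtimes_\alpha\mathbb R$, where $M_0$ has a normal faithful semi-finite trace $\varphi$. Crossed products by $\mathbb R$ preserve injectivity [Co], so $M_0$ is not injective. By [P1, Lemma 0.1], there is a projection $p\in M_0$ with $\varphi(p)<\infty$ such that $P=pM_0p$ is not injective. Choose $z$ and $x_j$ in $P$ as in (1.6).

Represent $M$ on $L_2(\mathbb R;L_2(\varphi))$ in the usual way: $\mathbb R$ acts by translations, and $x\in M_0$ acts by $(xf)(t)=\alpha_{-t}(x)f(t)$. The operators $(y_jf)(t)=f(t)x_j$ commute with $M$, and $\|y\|_{oh}\le\|x\|_{oh}$. For $\xi=(\varepsilon\varphi(z))^{-1/2}1_{[0,\varepsilon]}z$ we have
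$$\sum\langle x_jy_j\xi,\xi\rangle=\frac1{\varepsilon\varphi(z)}\int_0^\varepsilon\sum\varphi\big(\alpha_{-t}(x_j)x_j\big)\,dt.$$
This tends to $m$ as $\varepsilon\to0$, which proves the claim.

Now put $T_j=25\,y_j/\sqrt m$. Then $\|T\|_{oh}\le1/4$ and $\sum\langle x_jT_j\xi,\xi\rangle>22\sqrt m>10\sqrt n$. Let $\pi$ be the representation of $A$ obtained through $A\to A^{**}\to M$. By Kaplansky's density theorem, the last inequality persists when the $x_j$ are replaced by suitable self-adjoint contractions $a_j\in A$. ∎

**Proof of Lemma 1.2.** Every $b\in\mathcal S_n''$ commutes with $r_j+r_j^*$, so we may define
$$\partial_j(b)=[r_j^*,b]=[b,r_j].$$
Using these two expressions in turn, we get
$$r_i^*\partial_j(b)=r_i^*br_j-\delta_{ij}b=\partial_i(b)r_j.$$
Let $w=(i_1,\dots,i_k)$ be a word of length $k\ge1$, and put $T_w=T_{i_1}\cdots T_{i_k}$. Iterating the last identity gives two formulas for one operator:
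$$D_w(b):=r_{i_1}^*\cdots r_{i_{k-1}}^*\partial_{i_k}(b)=\partial_{i_1}(b)\,r_{i_2}\cdots r_{i_k}.$$
Since $\sum r_jr_j^*\le1$, the first and second formulas yield respectively
$$\sum_{|w|=k}D_w(b)^*D_w(b)\le\sum_j\partial_j(b)^*\partial_j(b),\qquad\sum_{|w|=k}D_w(b)D_w(b)^*\le\sum_j\partial_j(b)\partial_j(b)^*.$$
The column with entries $r_j^*b-br_j^*$ and the row with entries $br_j-r_jb$ both have norm at most $2\|b\|$. So both right hand sides have norm at most $4\|b\|^2$.

The same argument applies to $b\in M_q(\mathcal S_n'')$, with $1\otimes r_j$ in place of $r_j$. By Lemma 0.1(b), for every family $(Z_w)_{|w|=k}$ in $B(H)$,
$$\Big\|\,b\mapsto\sum_{|w|=k}Z_w\otimes D_w(b)\Big\|_{cb}\le2\|Z\|_{oh}.\tag{1.8}$$

By Lemma 0.1(a), $\|(T_w)_{|w|=k}\|_{oh}\le4^{-k}$. Hence the series
$$\rho_T(b)=1\otimes b+\sum_{k\ge1}\sum_{|w|=k}T_w\otimes D_w(b)$$
converges in $cb$-norm. Its terms are normal, so $\rho_T$ is a normal linear map. A telescoping sum gives
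$$\|(T_w-T'_w)_{|w|=k}\|_{oh}\le k\,4^{1-k}\|T-T'\|_{oh}.$$
Since $2\sum_{k\ge1}k\,4^{1-k}=32/9<4$, (1.4) follows from (1.8). Formula (1.3) follows from (1.1) and $r_i^*e=0$. Clearly $\rho_T(1)=1$.

It remains to check multiplicativity. Let $\mathcal E\subset H\otimes\mathcal F$ be the dense subspace of vectors with only finitely many nonzero homogeneous components, and put
$$U=\sum T_j\otimes r_j^*.$$
This operator lowers the degree, so $1-U$ is a bijection of $\mathcal E$, with inverse $\sum_{k\ge0}U^k$. If $b$ is a polynomial in the $s_j$, then $1\otimes b$ preserves $\mathcal E$, and on $\mathcal E$ we have
$$(1-U)^{-1}(1\otimes b)(1-U)=1\otimes b+\sum_{k\ge1}U^{k-1}[U,1\otimes b]=\rho_T(b).\tag{1.9}$$
Thus $\rho_T$ is multiplicative on polynomials. It preserves their adjoints because the operators (1.3) are self-adjoint. Being normal, $\rho_T$ is a $*$-representation of $\mathcal S_n''$. ∎

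For the Calkin algebra we need matrix models of the semicircular system. Almost every realization of suitably normalized independent Gaussian self-adjoint matrices has the following properties. Polynomials are always in noncommuting self-adjoint variables, and $\mathrm{tr}$ is the normalized trace.

**Theorem 1.4** (Haagerup–Thorbjørnsen [HT]). *There are $n$-tuples $X^N=(X_1^N,\dots,X_n^N)$ of self-adjoint $N\times N$ matrices such that, for every scalar polynomial $f$, as $N\to\infty$,*
$$\mathrm{tr}\,f(X^N)\to\langle f(d)\Omega,\Omega\rangle\qquad\text{and}\qquad\|f(X^N)\|\to\|f(d)\|.$$

Let $\mathcal M=\prod M_N$, and let $\mathcal J$ be the ideal of sequences tending to zero in norm. The theorem embeds $\mathcal D_n\simeq\mathcal S_n$ into $\mathcal M/\mathcal J$. If $C$ is exact, then $C\otimes_{\min}(\mathcal M/\mathcal J)=(C\otimes_{\min}\mathcal M)/(C\otimes_{\min}\mathcal J)$. Consequently, as observed in [HT], every polynomial $f$ with coefficients in an exact C\*-algebra satisfies
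$$\limsup_N\|f(X^N)\|\le\|f(d)\|_{\min}.\tag{1.10}$$

**Proof of Theorem 1.1.** It is classical that (i) implies the other conditions. Assume (iv). The maximal tensor product preserves short exact sequences, so the LLP and then exactness give
$$A\otimes_{\max}Q=\frac{A\otimes_{\max}B(\ell_2)}{A\otimes K}=\frac{A\otimes_{\min}B(\ell_2)}{A\otimes K}=A\otimes_{\min}Q.$$
Thus (iv) implies (iii).

Now suppose that $A$ is not nuclear, and take the data of Lemma 1.3. Let $B$ be a unital C\*-algebra which contains a unital copy of $\mathcal S_n$ and admits a unital completely positive map $E:B\to\mathcal S_n''$ with $E(s_j)=s_j$.

By (1.3), $\pi(A)\otimes1$ commutes with the range of $\rho_T$. Hence $a\otimes b\mapsto(\pi(a)\otimes1)\rho_T(E(b))$ is contractive on $A\otimes_{\max}B$. Applying the vector state of $\xi\otimes\Omega$, we obtain
$$\Big\|\sum a_j\otimes s_j\Big\|_{A\otimes_{\max}B}\ge\sum\langle\pi(a_j)T_j\xi,\xi\rangle>10\sqrt n.$$
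By (1.2), the minimal and maximal norms on $A\otimes B$ differ. It remains to see that $C^*_\lambda(\mathbb F_2)$ and $Q$ can serve as $B$.

Choose free generators $g_1,\dots,g_n$ of a subgroup of $\mathbb F_2$. Choose also a continuous real function $f$ on the circle which carries Haar measure to the semicircle law. The elements $f(\lambda(g_j))\in C^*_\lambda(\mathbb F_2)$ form a free semicircular system for the faithful canonical trace. We take for $E$ the trace preserving conditional expectation onto the von Neumann algebra they generate.

For $Q$, use the inclusions $\mathcal S_n\subset\mathcal M/\mathcal J\subset Q$, with $\mathcal M$ acting block diagonally. We take for $E$ the composition of three maps. The first is the block diagonal expectation $Q\to\mathcal M/\mathcal J$. The second is the quotient map onto a tracial ultraproduct of the $M_N$. The third is the trace preserving expectation onto the copy of $\mathcal S_n''$ generated there by the sequences $(X_j^N)_N$. ∎

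**Remark.** Condition (ii) has no counterpart for inclusions, unlike the criteria of [P1]. Let $A=C^*(\mathbb F_\infty)\subset B(H)$, and write $B=C^*_\lambda(\mathbb F_2)$ as $C/J$, where $C$ has the WEP [K]. Then $A\otimes_{\max}B=(A\otimes_{\min}C)/(A\otimes_{\min}J)$, and this embeds into the corresponding quotient for $B(H)$. Hence $A\otimes_{\max}B\to B(H)\otimes_{\max}B$ is isometric. Nevertheless, by [JNVWY] and [K], there is no weak expectation $B(H)\to A^{**}$.

## §2. Extensions.

For separable $A$, the class of an extension $\beta:A\to Q$ is invertible in $\mathrm{Ext}(A)$ exactly when $\beta$ has a completely positive contractive lifting [Ar]. A failure of the LLP only supplies a completely positive map which does not lift. We now produce a $*$-homomorphism.

**Theorem 2.1.** *Let $A$ be a separable exact C\*-algebra which is not nuclear. There is an injective $*$-homomorphism $\beta:A\to Q$, unital if $A$ is unital, which has no completely contractive lifting. Consequently, for separable exact $A$, the semigroup $\mathrm{Ext}(A)$ is a group if and only if $A$ is nuclear.*

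The idea is to cut down the tuple $T$ by a quasicentral approximate unit, a device familiar from [Ar], [V] and [K]. The estimate (1.4) then leads to almost multiplicative perturbations of $a\mapsto a\otimes1$ by elements of $K\otimes\mathcal D_n$. In these we replace $d$ by matrices. All C\*-tensor products in this section are minimal.

We will use the following distance estimate.

**Theorem 2.2** (Christensen [Ch]). *If $M\subset B(H)$ is a von Neumann algebra and $y\in B(H)$, then $\mathrm{dist}(y,M')$ is at most the $cb$-norm of the map $b\mapsto[y,b]$ on $M$.*

For elements of $K\otimes\mathcal R_n$, the approximating operator can be found at the C\*-level.

**Corollary 2.3.** *Let $y\in K\otimes\mathcal R_n$, and let $\delta$ be the $cb$-norm of $b\mapsto[y,1\otimes b]$ on $\mathcal S_n''$. Then $\mathrm{dist}(y,K\otimes\mathcal D_n)\le\delta$.*

**Proof.** We use the free Ornstein–Uhlenbeck maps, whose construction we recall. Fix $0<t<1$. Let $\widetilde{\mathcal F}$ be the full Fock space over $\mathbb C^n\oplus\mathbb C^n$, and let $V:\mathcal F\to\widetilde{\mathcal F}$ be the isometry given by the first summand. Let $\widetilde r_j$ be right creation by $f_j=(te_j,\sqrt{1-t^2}\,e_j)$, where $(e_j)$ is the canonical basis.

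Complete $(f_j)$ to an orthonormal basis, and split off from each word its longest terminal segment in the letters $f_j$. This identifies $\widetilde{\mathcal F}$ with $H_0\otimes\mathcal F$ for some Hilbert space $H_0$, in such a way that $\widetilde r_j=1\otimes r_j$. Thus
$$\Psi_t(x)=V^*(1\otimes x)V$$
is a normal unital completely positive map on $B(\mathcal F)$. Since $\widetilde r_j^{\,*}V=tVr_j^*$, it multiplies each monomial $r_{i_1}\cdots r_{i_l}r^*_{i_{l+1}}\cdots r^*_{i_k}$ by $t^k$. These monomials span a dense subspace of $\mathcal R_n$, so
$$\lim_{t\to1}\|\Psi_t(x)-x\|=0\qquad(x\in\mathcal R_n).\tag{2.1}$$

Next we check that $\Psi_t(\mathcal D_n'')\subset\mathcal D_n$. For $w=(i_1,\dots,i_k)$, consider the Wick product
$$P_w=\sum_{l=0}^kr_{i_1}\cdots r_{i_l}r^*_{i_{l+1}}\cdots r^*_{i_k}.$$
The recursion $d_jP_w=P_{(j,w)}+\delta_{ji_1}P_{(i_2,\dots,i_k)}$ shows that the span of the $P_w$ is the algebra of polynomials in $d$. The vectors $P_w\Omega$ form an orthonormal basis of $\mathcal F$. Moreover,
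$$\Big\|\sum_{|w|=k}c_wP_w\Big\|\le(k+1)\Big(\sum|c_w|^2\Big)^{1/2}.$$
Indeed, the part corresponding to each $l$ has the norm of a matrix whose entries are the $c_w$.

Let $x\in\mathcal D_n''$, with $x\Omega=\sum c_wP_w\Omega$. Since $\Psi_t(P_w)=t^{|w|}P_w$ and $\Psi_t$ is normal, we have $\Psi_t(x)\in\mathcal D_n''$ and $\Psi_t(x)\Omega=\sum t^{|w|}c_wP_w\Omega$. As $\Omega$ is separating, $\Psi_t(x)$ equals the norm convergent series $\sum_kt^k\sum_{|w|=k}c_wP_w$. So it lies in $\mathcal D_n$.

Finally, let $\varepsilon>0$. Theorem 2.2 gives $y'\in B(H)\,\overline\otimes\,\mathcal D_n''$ with $\|y-y'\|\le\delta+\varepsilon$. Choose a finite rank projection $p$ such that $y_p=(p\otimes1)y(p\otimes1)$ is within $\varepsilon$ of $y$, and define $y_p'$ likewise. Then $(\mathrm{id}\otimes\Psi_t)(y_p')$ belongs to $K\otimes\mathcal D_n$, and its distance to $y$ is at most
$$\varepsilon+\|y_p-(\mathrm{id}\otimes\Psi_t)(y_p)\|+\delta+\varepsilon.$$
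We conclude by (2.1). ∎

Exactness plays no role in the next step. Let $A$ be separable and non-nuclear, and take the data of Lemma 1.3. Restrict them to the separable subspace generated by $\xi$ under $\pi(A)$ and the $T_j$. Then add a faithful nondegenerate representation of infinite multiplicity on a separable space, on which we set $T_j=0$. This preserves (1.5), so we may assume that
$$A\subset B(H),\qquad H\text{ is separable},\qquad A\cap K=\{0\}.$$
Fix a countable dense $*$-subalgebra $A_0\subset A$ over $\mathbb Q+i\mathbb Q$ which contains the $a_j$, and the unit if there is one.

**Lemma 2.4.** *There are integers $N_k\to\infty$ and maps $\theta_k:A_0\to B(H)\otimes M_{N_k}$, unital if $A$ is unital, with the following properties.*

*(a) For $a\in A_0$, the operator $\theta_k(a)-a\otimes1$ is compact, and $\limsup_k\|\theta_k(a)-a\otimes1\|\le2\|a\|$.*

*(b) For $a,b\in A_0$ and $\mu\in\mathbb Q+i\mathbb Q$, the operators*
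$$\theta_k(ab)-\theta_k(a)\theta_k(b),\qquad\theta_k(a+\mu b)-\theta_k(a)-\mu\theta_k(b),\qquad\theta_k(a^*)-\theta_k(a)^*$$
*are compact and tend to zero in norm.*

*(c) For every $k$,*
$$\Big\|\sum_j\theta_k(a_j)\otimes\overline{X_j^{N_k}}\Big\|>10\sqrt n.$$

**Proof.** By [Ar], there are positive finite rank contractions $\chi_k$ tending strongly to $1$, such that $\|[a,\chi_k]\|\to0$ for all $a\in A$. Put $T_j^{(k)}=\chi_kT_j\chi_k$. By Lemma 0.1(a), $\|T^{(k)}\|_{oh}\le1/4$. Let $\rho_k=\rho_{T^{(k)}}$.

*Step 1: there is a unitary $W_k\in1+K\otimes\mathcal R_n$ such that*
$$\rho_k(b)=W_k(1\otimes b)W_k^*\qquad(b\in\mathcal S_n'').\tag{2.2}$$

Let $U=\sum_jT_j^{(k)}\otimes r_j^*\in K\otimes\mathcal R_n$, and let $p$ be the range projection of $\chi_k$. For $l\ge1$, (1.1) and the definition of the $oh$-norm give
$$\|U^l\|^2=\Big\|\sum_{|w|=l}T^{(k)}_w\,p\,(T^{(k)}_w)^*\Big\|\le\Big\|\sum_{|w|=l}T^{(k)}_w\,p\,(T^{(k)}_w)^*\Big\|_{S_2}\le16^{-l}\|p\|_{S_2}.$$
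Hence $S=(1-U)^{-1}$ exists as a bounded operator and belongs to $1+K\otimes\mathcal R_n$.

By (1.9), $\rho_k(s_j)S=S(1\otimes s_j)$. This identity and its adjoint show that $S^*S$ commutes with each $1\otimes s_j$. So the unitary $W_k=S(S^*S)^{-1/2}$ satisfies (2.2) on the generators, and hence on $\mathcal S_n''$ by normality.

*Step 2: for $a\in A+\mathbb C1$, the elements*
$$y_k(a)=W_k^*(a\otimes1)W_k-a\otimes1\in K\otimes\mathcal R_n$$
*satisfy $\mathrm{dist}(y_k(a),K\otimes\mathcal D_n)\to0$.*

By linearity we may assume that $a=v$ is unitary. Since $v$ commutes with $T_j$,
$$vT_j^{(k)}v^*=(v\chi_kv^*)\,T_j\,(v\chi_kv^*).$$
Lemma 0.1(a) then gives $\|vT^{(k)}v^*-T^{(k)}\|_{oh}\le\frac12\|[v,\chi_k]\|$. By (1.3), conjugation by $v\otimes1$ transforms $\rho_k$ into the representation associated with $vT^{(k)}v^*$. So (1.4) shows that the map
$$b\mapsto[y_k(v),1\otimes b]=W_k^*\,[v\otimes1,\rho_k(b)]\,W_k$$
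has $cb$-norm at most $2\|[v,\chi_k]\|$. This tends to zero, and Corollary 2.3 applies.

*Step 3: passage to matrices.* For each $a\in A_0$, choose polynomials $q_{k,a}$ with coefficients in $K$ such that
$$\|y_k(a)-q_{k,a}(d)\|\to0\qquad(k\to\infty).$$
In the unital case take $q_{k,1}=0$. Let $Y_{k,a}$ be the polynomial $a+q_{k,a}$. Then
$$\|Y_{k,a}(d)-W_k^*(a\otimes1)W_k\|\to0,\qquad\limsup_k\|q_{k,a}(d)\|\le2\|a\|.\tag{2.3}$$

By (2.2), the operator $\sum_jW_k^*(a_j\otimes1)W_k(1\otimes s_j)$ is unitarily equivalent to $\sum_j(a_j\otimes1)\rho_k(s_j)$. The vector state of $\xi\otimes\Omega$ takes the value $\sum_j\langle a_jT_j^{(k)}\xi,\xi\rangle$ on the latter, and this converges to the sum in (1.5). After discarding finitely many $k$, we therefore have
$$\Big\|\sum_jY_{k,a_j}(d)(1\otimes s_j)\Big\|>10\sqrt n.\tag{2.4}$$

We claim that any polynomials $Y_1,\dots,Y_n$ with coefficients in $B(H)$ satisfy
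$$\liminf_N\Big\|\sum_jY_j(X^N)\otimes\overline{X_j^N}\Big\|\ge\Big\|\sum_jY_j(d)(1\otimes s_j)\Big\|.\tag{2.5}$$
To see this, let $M_N\otimes\overline{M_N}$ act on $L_2(M_N,\mathrm{tr})$ by $(x\otimes\overline y)z=xzy^*$. The finite sums $\sum h_i\otimes f_i(d)\Omega$, with $h_i\in H$ and $f_i$ scalar polynomials, are dense in $H\otimes\mathcal F$. Associate with such a sum the vector $\sum h_i\otimes f_i(X^N)$ of $H\otimes L_2(M_N,\mathrm{tr})$. By Theorem 1.4, the norms of these vectors converge to the norm of the original sum.

Also $s_jf(d)\Omega=f(d)d_j\Omega$. Hence, for scalar polynomials $f,f',g$,
$$\mathrm{tr}\big(f'(X^N)^*g(X^N)f(X^N)X_j^N\big)\longrightarrow\big\langle g(d)s_jf(d)\Omega,f'(d)\Omega\big\rangle.$$
So the matrix coefficients of the operator on the left of (2.5) converge to the corresponding coefficients of the operator on the right. This proves (2.5).

Now form the expressions in (b) with the polynomials $Y_{k,a}$ in place of $\theta_k(a)$. There are countably many such expressions. Each has coefficients in $K$, and by (2.3) its value at $d$ tends to zero as $k\to\infty$. Arrange these expressions, together with the $q_{k,a}$ for $a\in A_0$, in a single list indexed independently of $k$.

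Apply (1.10) with coefficients in $K$. For fixed $k$ and all large $N$, each of the first $k$ polynomials in the list has norm at $X^N$ at most $1/k$ more than its norm at $d$. Choose such an $N_k\ge k$, and put
$$\theta_k(a)=Y_{k,a}(X^{N_k}).$$
Then (a) and (b) hold. By (2.4) and (2.5), so does (c) if $N_k$ is large enough. ∎

**Proof of Theorem 2.1.** Take the maps of Lemma 2.4. For $a\in A_0$, consider the bounded operator
$$\Theta(a)=\bigoplus_k\theta_k(a)\quad\text{on}\quad\widehat H=\bigoplus_kH\otimes\mathbb C^{N_k},$$
and let $\beta(a)$ be its image in the Calkin algebra of $\widehat H$. A direct sum of compact operators whose norms tend to zero is compact. So by (b), $\beta$ is a $*$-homomorphism on $A_0$. By (a) and $A\cap K=\{0\}$,
$$\|a\|\le\|\beta(a)\|\le3\|a\|.$$
Thus $\beta$ extends to an injective $*$-homomorphism on $A$, which is unital if $A$ is.

We now use exactness. Applying (1.10) to the conjugate algebra $\overline A$, and then (1.2), gives
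$$\limsup_N\Big\|\sum a_j\otimes\overline{X_j^N}\Big\|=\limsup_N\Big\|\sum\overline{a_j}\otimes X_j^N\Big\|\le2\sqrt n.\tag{2.6}$$

Let $\psi_k$ be complete contractions from $A$ into any C\*-algebras containing the elements $\theta_k(a_j)$. By (2.6),
$$\limsup_k\Big\|\sum_j\psi_k(a_j)\otimes\overline{X_j^{N_k}}\Big\|\le2\sqrt n.$$
Compare this with (c). Since $\|X_j^N\|\to2$, we obtain
$$\liminf_k\sum_j\|\psi_k(a_j)-\theta_k(a_j)\|\ge4\sqrt n.\tag{2.7}$$

Suppose that $\psi:A\to B(\widehat H)$ were a completely contractive lifting of $\beta$, and let $\psi_k$ be its compression to the $k$-th summand. Each $\psi(a_j)-\Theta(a_j)$ is compact, so its diagonal blocks $\psi_k(a_j)-\theta_k(a_j)$ tend to zero in norm. This contradicts (2.7).

The last assertion of the theorem follows, since for nuclear $A$ the liftings exist by [CE1]. ∎

We end with three further consequences. Recall that a separable C\*-algebra is weakly semiprojective if each of its $*$-homomorphisms into a quotient $\prod B_k/\bigoplus B_k$ lifts to a $*$-homomorphism into $\prod B_k$. We write $\mathcal O_2^\omega$ for the norm ultrapower of the Cuntz algebra along a free ultrafilter $\omega$ on $\mathbb N$.

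**Corollary 2.5.**

*(i) If a countable group $G$ has an exact non-amenable subgroup, then $\mathrm{Ext}(C^*_\lambda(G))$ is not a group. This applies in particular whenever $G$ contains $\mathbb F_2$.*

*(ii) Every separable exact weakly semiprojective C\*-algebra is nuclear.*

*(iii) If $A$ is separable, unital and exact, and all its unital embeddings into $\mathcal O_2^\omega$ are unitarily conjugate, then $A$ is nuclear.*

**Proof.** (i) Exactness was used only in (2.6), and there only for an algebra containing the $a_j$. Let $G_0$ be the given subgroup. By Kesten's criterion and Fell's absorption principle, there are $g_1,\dots,g_m\in G_0$ with
$$\|(\lambda(g_i))\|_{oh}^2=\Big\|\sum\lambda(g_i)\Big\|<m.$$
Run the finite case of the proof of Lemma 1.3 on $\ell_2(G)$, with $u_i=\lambda(g_i)$ and $z=1$. We can take $a_j=x_j$, and these elements lie in the exact algebra $C^*_\lambda(G_0)$. The rest of the proof of Theorem 2.1 is unchanged.

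(ii) Suppose that $A$ is separable, exact and not nuclear. By Lemma 2.4(a) and (b), the $\theta_k$ define a $*$-homomorphism
$$\theta:A\to\prod C_k\Big/\bigoplus C_k,\qquad C_k=A\otimes1+K\otimes M_{N_k}.$$
By (2.7), it does not lift to a $*$-homomorphism into $\prod C_k$.

(iii) Suppose in addition that $A$ is unital. Each $C_k$ is a split extension of $A$ by the compact operators, so it is separable, unital and exact. It therefore embeds unitally into $\mathcal O_2$ [KP]. The $\theta_k$ now define a unital $*$-homomorphism $A\to\mathcal O_2^\omega$, which is injective because $\|\theta_k(a)\|\ge\|a\|$.

Unitaries of $\mathcal O_2^\omega$ lift to sequences of unitaries. If our embedding were conjugate to a constant embedding $A\subset\mathcal O_2\subset\mathcal O_2^\omega$, it would thus be represented by a sequence of $*$-homomorphisms $\psi_k:A\to\mathcal O_2$. This contradicts (2.7). ∎

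**Remark.** The case of an arbitrary non-amenable group $G$ is not settled here. Lemma 2.4 applies to $C^*_\lambda(G)$, but we have no substitute for (2.6) when every exact subgroup of $G$ is amenable.
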